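\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\cW}{\mathcal{W}}
\def\d{\partial}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title{Scale-dependent stochastic quantization\\ in the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Langevin equation with the wavelet-defined random force of \cite{A1} is solved beyond perturbation theory, with the force acting at all small scales, in the dimension where the interaction is marginal. It is enough that the strength of the force at resolution $a$ fall off as a fixed power of $|\ln a|$. The ultraviolet cutoff is removed for short fictitious times in the six-dimensional $\phi^3$ theory and in the gauge-fixed four-dimensional Yang--Mills theory, and for all times in the four-dimensional $\phi^4$ theory. In four dimensions the only counterterm is a mass.
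\end{abstract}

\section{Introduction}
Since the work of Parisi and Wu \cite{PW}, Euclidean field theories have been studied as relaxation processes. A field with action $S$ acquires a fictitious time $\tau$ and obeys the Langevin equation $\d_\tau\phi+\delta S/\delta\phi=\eta$ with a Gaussian force $\eta$. Altaisky \cite{A1,A2} proposed to assemble $\eta$ from independent wavelet components, one for each resolution $a$, with an adjustable strength $D(a)\ge0$. On the torus $\T^d=(\R/2\pi\mathbb Z)^d$, and with resolutions $2^{-N-1}<a\le1$, this force has zero mean and the correlator
\begin{equation}\label{force}
\begin{gathered}
\langle\eta^N(x,\tau)\eta^N(x',\tau')\rangle=\frac{2\delta(\tau-\tau')}{(2\pi)^d}\sum_{p\in\mathbb Z^d}e^{ip(x-x')}\Delta_N(p),\\
\Delta_N(p)=\frac2{C_\psi}\int_{2^{-N-1}}^1\frac{da}a\,\tilde\psi(ap)\tilde\psi(ap)^\dagger D(a).
\end{gathered}
\end{equation}
Here $C_\psi$ is a normalization constant. We take the basic wavelet $\psi$ to be smooth, real, even, of zero mean and supported in the unit ball; it may be matrix-valued. A constant $D$ corresponds to white noise at small scales. A single band of resolutions gives a force that is smooth in $x$, as in continuum regularization \cite{BHST}. It was observed in \cite{A1} that the one-loop diagrams of the $\phi^3$ theory and of the non-Abelian gauge theory then converge.

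The theory of singular stochastic equations \cite{H,GIP,K} allows the small scales to be restored, provided the equation is subcritical. Local solutions are known in the whole subcritical range \cite{BCCH,D}, and so are global bounds for $\phi^4$ \cite{CMW,DGR}. Gauge fields have been treated in two and three dimensions \cite{CCHS,BCHZ}. For $\phi^4$ and gauge fields in $d=4$, and for $\phi^3$ in $d=6$, subcriticality means $D(a)\lesssim a^\varkappa$ with some $\varkappa>0$. The number of diagrams to be controlled grows without bound as $\varkappa\to0$. Critical equations have mostly been studied with a coupling that tends to zero as the cutoff is removed, as in \cite{CSZ}, and the equilibrium $\phi^4_4$ theory has only Gaussian limits \cite{ADC}.

In this paper the coupling is fixed and the power of $a$ is replaced by a power of its logarithm:
\begin{equation}\label{D}
D(a)\le C(1+|\ln a|)^{-\gamma},\qquad\gamma=10d+22 .
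\end{equation}
Such a force can have the same scaling exponent as white noise, and no finite family of diagrams then suffices. To our knowledge the equations below have not been solved in this regime.

Let $\alpha\in\{1,2\}$ be the dimension of the field, and put $d=2\alpha+2$, $\beta=\alpha+2$. The field may have several real components. The interaction is any real polynomial of the form
$$V(\phi)=V_3(\phi,\phi,\phi)+V_2(\phi,\d\phi)\quad(d=4),\qquad V(\phi)=V_2(\phi,\phi)\quad(d=6),$$
with multilinear $V_2,V_3$. For $m\ge0$ let $\phi_N$ be the maximal solution of
\begin{equation}\label{le}
(\d_\tau-\d^2+m^2)\phi_N=V(\phi_N)+c_N\phi_N+h_N+\eta^N,\qquad\phi_N|_{\tau=0}=\phi_0 .
\end{equation}

\begin{theorem}\label{main}
Assume \eqref{D}. There are non-random counterterms, independent of $\phi_0$, with the properties below. For $d=4$, $c_N$ is a constant matrix and $h_N=0$. For $d=6$, $c_N$ and $h_N$ are bounded functions of $\tau$.
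\begin{enumerate}
\item[(a)] For every smooth $\phi_0$ there is a random time $T_*$, with $\mathrm P(T_*<T)=O(\sqrt T)$ as $T\to0$, such that $\phi_N$ exists on $[0,T_*)$ with probability tending to one. On this interval $\phi_N$ converges in probability, as a distribution, to a limit $\phi$.
\item[(b)] On the same interval $\phi$ is the sum of its renormalized tree expansion, which converges geometrically.
\item[(c)] The interaction survives the limit: if $V$ does not vanish on constant fields, the map $\phi_0\mapsto\phi$ is not affine. The precise statement is \eqref{nonlin}.
\end{enumerate}
\end{theorem}

The proof uses the effective force of Kupiainen \cite{K}, developed further by Duch \cite{D}. What we add is control of all orders at once. Under \eqref{D} the force is small everywhere at all sufficiently fine scales. We show that the expansion of the effective force at scale $2^{-n}$ converges in a disc of radius $n$. The growth of this radius pays for the range of the large trees, provided the counterterm of each scale is cut off at an order proportional to $n$.

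Sections~\ref{scalar} and~\ref{gauge} give the scalar and the gauge examples. Sections~\ref{eff} and~\ref{cont} contain the proofs.

\section{Scalar field theory}\label{scalar}
The model of \cite{A1} has the action
$$S=\int d^dx\Big[\frac12(\d\phi)^2+\frac{m^2}2\phi^2+\frac\lambda{3!}\phi^3\Big],$$
so that $V=-\lambda\phi^2/2$. In $d=6$ Theorem~\ref{main} applies to every real $\lambda$, with $\gamma=82$. The counterterms are a mass and a tadpole. They depend on $\tau$ because the force is switched on at $\tau=0$. The potential is unbounded below, and we claim nothing beyond $T_*$.

For the potential $\lambda\phi^4/4!$ in $d=4$ we have $V=-\lambda\phi^3/3!$ and $\gamma=62$. Here the restriction on time disappears.

\begin{theorem}\label{global}
In the four-dimensional $\phi^4$ theory with a force satisfying \eqref{D}, for every $\lambda>0$, every smooth $\phi_0$ and every $T<\infty$, the solutions $\phi_N$ converge in probability as distributions on $(0,T)\times\T^4$.
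\end{theorem}

The one-loop vertex correction contains $\int d^4p\,\Delta_N(p)/(p^2+m^2)^2$, which grows like $\int D(a)\,da/a$. We therefore expect the true threshold to be $\gamma=1$. We do not prove this, and the exponent in \eqref{D} is not optimized. The limit $\tau\to\infty$ is not treated.

\section{Non-Abelian gauge theory}\label{gauge}
Take $d=4$, a compact simple gauge group and the action $S=\frac14\int F^a_{\mu\nu}F^a_{\mu\nu}$. With Zwanziger's gauge-fixing drift $D_\mu\d_\nu A_\nu$ \cite{Z}, the Langevin equation is
\begin{equation}\label{ym}
(\d_\tau-\d^2)A_\mu=g[A_\nu,2\d_\nu A_\mu-\d_\mu A_\nu]+g^2[A_\nu,[A_\nu,A_\mu]]+c_NA_\mu+\eta^N_\mu .
\end{equation}
The force is diagonal in colour. It may be built on a radial scalar wavelet, or on $\psi_{\mu\nu}=(\delta_{\mu\nu}\d^2-\d_\mu\d_\nu)\psi_0$ with radial $\psi_0$. The second choice gives the transversal force of \cite{A1}.

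\begin{corollary}
For every $g\neq0$, under \eqref{D} with $\gamma=62$, equation \eqref{ym} has a nonlinear continuum limit in the sense of Theorem~\ref{main}, with a scalar counterterm $c_N$.
\end{corollary}
\begin{proof}
The interaction has the required form and is non-zero on constant fields with non-commuting components. The interaction, the law of the force and all choices in Section~\ref{eff} are invariant under constant gauge transformations and under the symmetries of the cube. So $c_N$ commutes with both groups, and is a multiple of the identity.
\end{proof}

The force is not gauge covariant, and no gauge invariance of the limit is claimed.

\section{Effective force}\label{eff}
We write $z=(\tau,x)$ and lift periodic objects to $\R^d$. The force is set to zero for $\tau\le0$, and $V$ stands for $1_{\tau>0}V$. Constants, including those implied by $\lesssim$, depend only on $d,m,V,\psi$, the constant in \eqref{D} and the kernels $\theta,K$ chosen below. The scale indices $n,j,l$ are at least $n_*$, a large constant of the same kind.

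\paragraph{Norms.}
For a derivative $\d^\nu$ let $\ord\nu$ be its order and $|\nu|$ its degree, in which $\d_\tau$ counts twice. Put
$$\rho_n=n^{-10},\qquad\kappa_n=\rho_n2^n,\qquad E_n=\rho_n^{\alpha+1}2^{\beta n}.$$
Fix a horizon $T$. Suprema are taken over $\tau<T$, and test functions are supported there. The norms of a field and of a force at level $n$ are
$$|\phi|_n=\max\Big\{\frac{\sup|\phi|}{\kappa_n^\alpha},\ \max_{1\le\ord\nu\le6}\frac{\sup|\d^\nu\phi|}{\rho_n^{\alpha+1}2^{n(\alpha+|\nu|)}}\Big\},\qquad\|f\|_n=\frac1{E_n}\sup_\chi\Big|\int f\chi\Big|,$$
where $\chi$ is subject to $\sum_{\ord\nu\le5}2^{-n|\nu|}\|\d^\nu\chi\|_{L^1}\le1$. For a map $\Phi$ from fields to forces, $\|\Phi\|_n$ is the supremum of $\|\Phi[\phi]\|_n$ over complex $\phi$ with $|\phi|_n\le1$.

Let $G$ be the retarded Green function of $\d_\tau-\d^2+m^2$. Choose a smooth $\theta$, radial in $x$, equal to one near the origin and supported in $|\tau|,|x|\le1$. Put $P_n=G\,\theta(4^n\tau,2^nx)$ and $G_n=P_n-P_{n+1}$. The kernel $G_n$ is smooth, with $\|\d^\nu G_n\|_{L^1}\lesssim2^{n(|\nu|-2)}$. Hence
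\begin{equation}\label{basic}
|\phi|_{n+1}\le\tfrac23|\phi|_n,\quad\|f\|_n\lesssim\|f\|_{n+1},\quad|G_nf|_{n+1}\lesssim\|f\|_{n+1},\quad\|V\|_n\lesssim\rho_n .
\end{equation}
The last step takes all of the remaining kernel, that is, we redefine $G_N=P_N$. Accordingly, in $|\phi|_{N+1}$ we keep only $\phi$ and its first spatial derivatives, and to $\|f\|_{N+1}$ we add $|P_Nf|_{N+1}$. The new norm of $f$ is $\lesssim E_N^{-1}\sup|f|$, and \eqref{basic} remains true.

Choose a smooth $K$, radial in $x$ and supported in $0<\tau<1$, $|x|<1$, with $\int K=1$ and vanishing moments of orders $1,\dots,4$. Let $K_l=4^{\beta l}K(4^l\tau,2^lx)$. As in \cite{CZ}, write
$$f=K_n*K_n*f+\sum_{l\ge n}(K_{l+1}-K_l)*(K_{l+1}+K_l)*f .$$
Moving the difference $K_{l+1}-K_l$ onto the test function and using Taylor's formula gives
\begin{equation}\label{tel}
\|f\|_n\lesssim E_n^{-1}\sum_{l\ge n}2^{-5(l-n)}\sup|K_l*f| .
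\end{equation}
At level $N+1$ this bounds the first of the two terms of the norm.

\paragraph{Bands.}
Split $\eta^N=\sum_{i=0}^N\eta_i$ into the independent bands $2^{-i-1}<a\le2^{-i}$, and let $\eta_{\ge n}$ be the sum over $n\le i\le N$. The correlator of $\eta_i$ vanishes at distances above $2^{1-i}$. Put
$$\sigma_i=(i+1)^{-10\beta-1},\qquad\mu_{n,i}=2^{-(n-i)d/2}\sigma_i/\sigma_n\quad(0\le i\le n).$$
Then $D\lesssim\sigma_i^2$ in band $i$. Also $\sum_i\mu_{n,i}\lesssim1$, and $\mu_{j,i}\le\mu_{n,i\wedge n}\le1$ for $j\ge n$, where $i\wedge n=\min(i,n)$.

By \eqref{force}, the variances of $K_l*\eta_i$ and $K_l*\eta_{\ge j}$ are $\lesssim4^l2^{id}\sigma_i^2$ and $\lesssim4^{\beta l}\sigma_j^2$. The second bound uses $\int_0^\infty|\tilde\psi(ap)|^2da/a\lesssim1$. The variances of $P_N\eta_i$ and $\d_xP_N\eta_i$ are $\lesssim4^{-N}2^{id}\sigma_i^2$ and $\lesssim2^{id}\sigma_i^2$. All these Gaussian fields are H\"older continuous on their own scale $2^{-l}$ (with $l=N$ for the last two). By the usual chaining bound, their suprema exceed the square roots of these quantities by at most a factor $C\sqrt l$, outside probability $O((1+T)4^{-l})$. With \eqref{tel} and $\sigma_j\le\rho_j^\beta/j$ this gives
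\begin{equation}\label{noise}
\|\eta_i\|_j\lesssim j^{-1/2}\rho_j\mu_{j,i}\quad(i<j),\qquad\|\eta_{\ge j}\|_j\lesssim j^{-1/2}\rho_j
\end{equation}
for all $n_0\le j\le N+1$, outside probability $O((1+T)2^{-n_0})$.

\paragraph{The expansion.}
Introduce a counting parameter $t$, whose physical value is $1$, and the bare force
$$U[\phi]=t\big(\eta^N+V(\phi)\big)+\sum_{k\ge2}t^k\sum_{j=n_*}^N\sum_{i=0}^jR_{j,k,i}[\phi].$$
The counterterms $R_{j,k,i}$ are non-random and affine in $\phi$, and are fixed below. The tree expansion is the expansion in $t$ of the solution of \eqref{le} with right-hand side $U[\phi_N]$. The effective forces $F_n=\sum_{k\ge1}t^kF_{n,k}$ are the formal series defined by
\begin{equation}\label{flow}
F_{N+1}=U,\qquad F_n[\phi]=F_{n+1}\big[\phi+G_nF_n[\phi]\big].
\end{equation}
For a series $\Phi$ without constant term, let $\zeta$ solve $\zeta[\phi]=\Phi[\phi+G_j\zeta[\phi]]$, and put $\cW_j(\Phi)=\zeta-\Phi$. The coefficient of $t^k$ in $\cW_j(\Phi)$ involves only the coefficients of $\Phi$ of orders below $k$.

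Coarse bands are correlated over long distances, so we label each term by the coarsest band it may contain: $F_{n,k}=\sum_{i=0}^nF_{n,k,i}$. At first order, $F_{n,1,i}=\eta_i$ for $i<n$ and $F_{n,1,n}=\eta_{\ge n}+V$. Let $F_n^{\ge i}$ be the part of $F_n$ with labels at least $i$. For $k\ge2$, let $W_{j,k,i}$ be the coefficient of $t^k$ in
$$\cW_j(F_{j+1}^{\ge i})-\cW_j(F_{j+1}^{\ge i+1})\quad(i<j),\qquad\cW_j(F_{j+1}^{\ge j})\quad(i=j),$$
and set
\begin{equation}\label{labels}
\begin{aligned}
F_{n,k,i}&=\sum_{j=n}^N(W_{j,k,i}+R_{j,k,i})\qquad(i<n),\\
F_{n,k,n}&=\sum_{j=n}^N\sum_{i=n}^j(W_{j,k,i}+R_{j,k,i})+\sum_{j=n_*}^{n-1}\sum_{i=0}^jR_{j,k,i}.
\end{aligned}
\end{equation}
Summing over the labels gives back \eqref{flow}. By induction on $k$, both $F_{n,k,i}$ and $W_{n,k,i}$ have the following properties.
\begin{itemize}
\item They are polynomial in $\phi$, of degree bounded in terms of $k$, and vanish for $\tau\le0$.
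\item They involve only the bands $i,i+1,\dots,N$.
\item Near a point $z$ they depend on $\phi$ and on the force only within the time $(k-1)4^{-n}$ before $z$ and the distance $(k-1)2^{-n}$ from it.
\end{itemize}

\paragraph{Counterterms.}
Put $w_{j,k}=C_1j^2\rho_j^2(j+1)^{-k}$. The constants $C_1$ and $C_2$ are fixed in the proof below. For $y=(\tau,x)$ and $\xi=(\xi_0,\xi_1)$ consider the field $\phi_{y,\xi}(\tau',x')=\kappa_j^\alpha\xi_0+\kappa_j^{\alpha+1}\xi_1\cdot(x'-x)$, and expand
$$E_j^{-1}\big(K_j*W_{j,k,i}[\phi_{y,\xi}]\big)(y)=\sum_qY_q(y)[\xi].$$
Here $Y_q$ is homogeneous of degree $q$ when $\xi_0$ and $\xi_1$ have degrees $\alpha$ and $\alpha+1$. We need only $q<\beta$. These terms contain the monomials $1$, $\xi_0$, $\xi_1$ and, if $\alpha=1$, $\xi_0^2$. Let $\hat Y_q$ be the nearest-point projection of the coefficient tensor $Y_q$ onto the Euclidean ball of radius $C_2k\,w_{j,k}\mu_{j,i}$.

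The mean $\langle\hat Y_q\rangle$ does not depend on $x$. The substitution $\phi(x)\to(-1)^\alpha\phi(-x)$, made also in the force, preserves the construction and the law of each band. It multiplies $Y_q(\tau,0)$ by $(-1)^{q-\alpha}$. So the only non-zero means have $q=\alpha$, or $q=0$ and $\alpha=2$. For these $q$ define
\begin{equation}\label{ct}
k_{j,q}=(\beta-q)(j+1)\ln2,\qquad R_{j,k,i}[\phi]=-1_{\tau>0}\,E_j\sum_{q:\ k\le k_{j,q}}\langle\hat Y_q\rangle[\kappa_j^{-\alpha}\phi].
\end{equation}
If $\alpha=1$, the mean is independent of $\tau$ once $\tau>k4^{-j}$, because the counterterms of lower order are constant. In that case we use this constant value in \eqref{ct} for all $\tau>0$.

This completes a recursion in $k$. Only finitely many $R_{j,k,i}$ are non-zero, and their sum is $c_N\phi+h_N$.

\begin{proposition}\label{prop}
There are events $\Omega^N_{n_0}$, increasing in $n_0$ and of probability at least $1-C(1+T)2^{-n_0}$, on which \eqref{noise} holds and
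\begin{equation}\label{bound}
\sum_{k\ge2}n^k\|F_{n,k,i}\|_n\le\rho_n\mu_{n,i}
\end{equation}
for all $n_0\le n\le N+1$, all $i\le n$ and all horizons up to $T$.
\end{proposition}

\begin{proof}
When $j,k,i$ are fixed we write $W,R$ for $W_{j,k,i},R_{j,k,i}$, and $w=w_{j,k}\mu_{j,i}$.

\emph{Step 1: the event.} The field $\hat Y_q-\langle\hat Y_q\rangle$ is bounded by $Ckw$. Divide $\R\times\T^d$ into cells of duration $Ck4^{-j}$ and width about $Ck2^{-i}$ (the whole circle, if that is shorter). Colour them with boundedly many colours, so that cells of one colour carry independent parts of the field. The $|K_l|$-mass of a cell is $\lesssim k^{d+1}4^{l-j}2^{-(i-l)_+d}$, and so is the sum of the squares of these masses.

For independent centred variables bounded by $b_1,b_2,\dots$, Hoeffding's inequality \cite{Ho} says that their sum exceeds $s(\sum b_c^2)^{1/2}$ in modulus with probability at most $2e^{-s^2/2}$. Apply it to each colour, with $s$ a large multiple of $\sqrt{jk}$. Since $d+2=2\beta$, we get
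\begin{equation}\label{hoef}
\big|K_l*(\hat Y_q-\langle\hat Y_q\rangle)\big|\lesssim\sqrt j\,k^{\beta+1}w\,2^{l-j}\,2^{-(i-l)_+d/2}
\end{equation}
at a given point, outside probability $O(e^{-C'jk})$, where $C'$ is as large as we wish. For $l>j$ the bound is trivial. For $l\le j$ the convolution has Lipschitz constant $\lesssim4^jkw$, so it is enough to check \eqref{hoef} at $(1+T)2^{Cj}$ points.

Let $\Omega_{n_0}^N$ be the event that \eqref{noise} and \eqref{hoef} hold for all $j\ge n_0$, all $k,i,q$, all $l\ge n_*$ and all $\tau<T$. A union bound gives the stated probability. The rest of the proof is deterministic and works for any horizon up to $T$. We prove \eqref{bound} for the partial sums, by induction on the highest order, at all levels together.

\emph{Step 2: one scale.} Let $\Phi$ be holomorphic on the unit ball of level $j+1$, with $\|\Phi\|=\|\Phi\|_{j+1}$ small, and let $|\phi|_j\le1$. By \eqref{basic} and Cauchy's estimate, $\zeta\mapsto\Phi[\phi+G_j\zeta]$ is a contraction of the ball $\|\zeta\|_{j+1}\le\|\Phi\|$. Its fixed point is holomorphic in $\Phi$, and $\|\cW_j(\Phi)[\phi]\|_{j+1}\lesssim\|\Phi\|^2$. Cauchy's estimate in $\Phi$ then gives
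$$\|(\cW_j(\Phi+\Psi)-\cW_j(\Phi))[\phi]\|_{j+1}\lesssim(\|\Phi\|+\|\Psi\|)\|\Psi\| .$$
Now drop from $F_{j+1}$ the orders $k$ and higher, which does not change $W_{j,k,i}$. By \eqref{basic}, \eqref{noise} and the induction hypothesis, the remaining part with label $i$ has norm $\lesssim j\rho_j\mu_{j+1,i}$ for $|t|\le j+1$. Cauchy's formula in $t$ yields, for a suitable $C_1$,
\begin{equation}\label{W}
\|W[\phi]\|_{j+1}\le w\qquad\text{for }|\phi|_j\le1,\quad j\ge n_0 .
\end{equation}

\emph{Step 3: averaging.} We show that \eqref{W} and \eqref{hoef} imply, for all $n_*\le n\le j$,
\begin{equation}\label{avg}
\|W+R\|_n\lesssim w_{j,k}\,\mu_{n,i\wedge n}\Big(\frac jn\Big)^{11}\Big(\sqrt j\,k^{\beta+1}+k\sum_{q:\ k>k_{j,q}}2^{(\beta-q)(j-n)}\Big),
\end{equation}
where $q$ runs over the values that occur in \eqref{ct}.

By \eqref{W}, $|K_j*W[\phi]|\lesssim E_jw$ on the unit ball of level $j$. By locality we may cut off the linear part of $\phi_{y,\xi}$ at distance $Ck2^{-j}$ from $y$. The result lies in that ball if $|\xi_0|\le1/2$ and $|\xi_1|\le c/k$. Cauchy's estimate in $\xi$ gives $|Y_q|\lesssim kw$ for $q<\beta$. Hence $\hat Y_q=Y_q$ for a suitable $C_2$.

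Let $|\phi|_n\le1$, and put
$$\epsilon=2^{n-j},\qquad\delta=\frac{\kappa_n}{\kappa_j}=\epsilon\Big(\frac jn\Big)^{10}\le1,\qquad\text{so that}\quad\frac{E_j}{E_n}=\epsilon^{-\beta}\Big(\frac nj\Big)^{10(\alpha+1)}.$$
Let $\xi(y)=(\kappa_j^{-\alpha}\phi(y),\kappa_j^{-\alpha-1}\d_x\phi(y))$. We split $W[\phi]$ into four parts.

(i) \emph{The part $W[\phi]-K_j*W[\phi]$.} Move $K_j$ onto a test function of level $n$. By the vanishing moments, the difference is $O(\epsilon^5)$ times a test function of level $j$. So this part has norm $\lesssim\epsilon^5wE_j/E_n\le w$.

(ii) \emph{The Taylor remainder.} Near $y$ write $\phi=\phi(y)+\ell+r$, where $\ell$ is the term linear in $x'-x$. Cut off $\ell$ and $r$ outside the region that influences $K_j*W$ at $y$. The three pieces have norms $\lesssim\delta^\alpha$, $k\delta^{\alpha+1}$ and $k^2\delta^\beta$ at level $j$. The polynomial
$$g(s)=E_j^{-1}\big(K_j*W[s^\alpha\phi(y)+s^{\alpha+1}\ell+s^\beta r]\big)(y)$$
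is therefore $O(w)$ for $|s|\le c/(k\delta)$. It is also $O(w)$ at $s=1$, since $|\phi|_j\le1$. Its coefficients of order $q<\beta$ are $Y_q(y)[\xi(y)]$, and they are $O(w(k\delta)^q)$. It follows that
$$\Big|g(1)-\sum_{q<\beta}Y_q(y)[\xi(y)]\Big|\lesssim w(k\delta)^\beta .$$
For $k\delta\le c/2$ this is Cauchy's estimate, and otherwise each term obeys the bound separately. So this part has norm $\lesssim w(k\delta)^\beta E_j/E_n=wk^\beta(j/n)^{10}$.

(iii) \emph{The fluctuations $E_j(Y_q-\langle\hat Y_q\rangle)[\xi]$.} A monomial of degree $q$ in $\xi(y)$ has derivatives $\lesssim\delta^q2^{n|\nu|}$ up to order five. Multiplication by it is thus bounded in $\|\cdot\|_n$. By \eqref{tel}, \eqref{hoef} and $d/2\le3$, this part has norm
$$\lesssim\sqrt j\,k^{\beta+1}w_{j,k}\,\mu_{j,i}\,\epsilon\,2^{-(i-n)_+d/2}\,E_j/E_n .$$
Here the critical dimension enters. Since $\beta-1=d/2$,
$$\mu_{j,i}\,\epsilon^{1-\beta}\,2^{-(i-n)_+d/2}=2^{-(n-i)_+d/2}\frac{\sigma_i}{\sigma_j}\le\mu_{n,i\wedge n}\Big(\frac jn\Big)^{10\beta+1}.$$
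So the norm is $\lesssim\sqrt j\,k^{\beta+1}w_{j,k}\mu_{n,i\wedge n}(j/n)^{11}$.

(iv) \emph{The means $E_j\langle\hat Y_q\rangle[\xi]$.} If $k>k_{j,q}$, such a term has norm $\lesssim kw\delta^qE_j/E_n\le kw2^{(\beta-q)(j-n)}$. If $k\le k_{j,q}$, it is cancelled by $R$, except in the layer $0<\tau\le k4^{-j}$ when $\alpha=1$. A test function of level $n$ has mass $\lesssim k\epsilon^2$ in this layer. So what is left has norm $\lesssim k^2w\epsilon^2\delta E_j/E_n\le k^2w$.

Together with $\mu_{j,i}\le\mu_{n,i\wedge n}$, these four bounds give \eqref{avg}.

\emph{Step 4: summation.} Let $n\ge n_0$ and $X=n/(j+1)$. For $j\ge n$ we have $X<1$ and
$$X^{k_{j,q}}\le e^{-(1-X)k_{j,q}}=2^{-(\beta-q)(j+1-n)}.$$
Multiply \eqref{avg} by $n^k$, and sum over $k$ and over the at most $j+1$ labels that enter one line of \eqref{labels}. After division by $\mu_{n,i}$, the terms with $j\ge n$ contribute at most a constant times
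$$\sum_{j\ge n}j^3\rho_j^2\Big(\frac jn\Big)^{11}\Big(\frac{\sqrt j}{(1-X)^{\beta+2}}+\frac j{(1-X)^2}\Big)\lesssim n^{\beta+11/2}\rho_n^2\le n^{-1/2}\rho_n .$$

There remain the counterterms with $j<n$, for which $X\ge1$. They are bounded by construction, whether or not $j\ge n_0$. The part of degree $q$ satisfies
$$n^k\|R_{j,k,i}\|_n\lesssim k\,j^2\rho_j^2\mu_{j,i}\Big(\frac nj\Big)^{30}X^k2^{-(\beta-q)(n-j)} .$$
Only $k\le k_{j,q}$ occurs, so the product of the last two factors is at most $\exp(-k_{j,q}(X-1-\ln X))$. The terms with $X\le2$ add up to $O(n^5\rho_n^2)$. Those with $X>2$ are exponentially small in $n$. These bounds come from the supremum norm, so they also hold at level $N+1$.

The total is $O(n^{-1/2}\rho_n\mu_{n,i})$, which proves \eqref{bound} if $n_*$ is large.
\end{proof}

\section{Continuum limit}\label{cont}
We now show the dependence on $N$ where needed.

\begin{lemma}\label{conv}
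For fixed $n\ge n_*$, $k$, $i$ and any horizon, $F^N_{n,k,i}$ converges in probability in the norm $\|\cdot\|_n$ as $N\to\infty$.
\end{lemma}
\begin{proof}
For $k=1$ the difference of two forces has the variance bound of $\eta_{\ge N}$, so its norm tends to zero by \eqref{tel}. Assume the claim for all orders below $k$. For fixed $j$, $W^N_{j,k,i}$ is a finite sum of compositions of $G_j$ with the multilinear parts of convergent polynomial maps, so it converges. Then $\hat Y_q$ converges in probability, uniformly in $y$. It is bounded, so its mean converges, and so does $R^N_{j,k,i}$. (For $\alpha=1$, use a horizon above $k4^{-j}$ here.)

Thus each term of \eqref{labels} converges. For large $J$ we have $k\le k_{j,q}$ whenever $j\ge J$. On $\Omega_J^N$, by \eqref{avg}, the terms with $j\ge J$ add up to $O_{n,k}(\sum_{j\ge J}j^{-5})$. Since $\mathrm P(\Omega_J^N)\to1$ uniformly in $N$, the sums converge as well.
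\end{proof}

\paragraph{The effective equation.}
On $\Omega_n^N$ and for $j\ge n$, the series $F_j$ converges for $|t|\le j$, with norm $\lesssim j\rho_j$. The two sides of \eqref{flow} are holomorphic there and have the same Taylor series, so they are equal. From now on $t=1$, unless stated otherwise. Proposition~\ref{prop} gives
\begin{equation}\label{FV}
\|F_j-V\|_j\lesssim j^{-1/2}\rho_j .
\end{equation}
Let $|u_n|_n\le1$ and $f=F_n[u_n]$. By \eqref{flow} and \eqref{basic}, the fields $u_{j+1}=u_j+G_jf$ satisfy
\begin{equation}\label{chain}
f=F_j[u_j],\qquad|u_{j+1}|_{j+1}\le\tfrac23|u_j|_j+C\rho_j .
\end{equation}
At level $N+1$ this says that $f=U[u_n+P_nf]$, and that $u_n+P_nf$ and its spatial gradient are bounded.

Let $u^0$ be the solution of the free equation with data $\phi_0$, extended smoothly and boundedly to $\tau<0$. Then $|u^0|_n\to0$, and we take $n$ so large that $|u^0|_n\le1/4$. Put $Q_n=G-P_n$, and
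$$f_N=U[\phi_N],\qquad u=u^0+Q_nf_N,\qquad\text{so that}\quad\phi_N=u+P_nf_N\quad(\tau>0).$$
Let $S$ be the largest horizon, at most $T$, up to which $\phi_N$ exists and $|u|_n\le3/4$. Before $S$, both $f_N$ and $F_n[u]$ solve $f=U[u+P_nf]$. This is a Volterra equation whose nonlinearity is locally Lipschitz in the spatial $C^1$ norm, so the two coincide:
\begin{equation}\label{effeq}
f_N=F_n^N[u],\qquad u=u^0+Q_nF^N_n[u].
\end{equation}
In particular $\phi_N$ stays bounded in $C^1$ and cannot explode at $S$. Hence $S<T$ only if $|u|_n$ reaches $3/4$.

The kernel $Q_n$ is smooth and retarded. Cut it smoothly into time slabs of thickness about $4^{-n}$. Each piece obeys the same $L^1$ bounds as $G_n$. Showing the horizon as a second subscript, we get for $f$ supported in $\tau\ge0$
\begin{equation}\label{Q}
|Q_nf|_{n,\tau}\lesssim\sum_{0\le b\le4^n\tau+1}\|f\|_{n,\,\tau-(b-1)_+4^{-n}} .
\end{equation}
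Suppose $u'=u^0+Q_nF'[u']$ on $[0,T)$ for another map $F'$, with $|u'|_n\le3/4$. On the ball of radius $3/4$ the map $F_n^N$ has Lipschitz constant $O(\rho_n)$, for every horizon. Apply \eqref{Q} to $u-u'$, absorb the terms $b=0,1$ into the left-hand side, and proceed from slab to slab. This gives, up to $S$,
\begin{equation}\label{stab}
|u-u'|_n+\|f_N-F'[u']\|_n\le C_{n,T}\|F_n^N-F'\|_n ,
\end{equation}
where the norm on the right has horizon $T$.

\begin{proof}[Proof of Theorem~\ref{main}]
Form the events $\Omega_n^N$ with $T=1$. Choose a subsequence along which the limits of Lemma~\ref{conv} are almost sure for all the horizons $4^{-n}$. Let $\Omega^\infty_n$ be the event that $\Omega_n^N$ occurs infinitely often along it. Its probability is at least $1-C2^{-n}$. On it the limits $F_j^\infty$, $j\ge n$, obey \eqref{bound}, \eqref{flow} and \eqref{FV}. Let $T_*=4^{-n}$, where $n$ is the least level for which $\Omega_n^\infty$ occurs and $|u^0|_n\le1/4$.

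Take the horizon $4^{-n}$, so that \eqref{Q} has at most three terms. Then $u\mapsto u^0+Q_nF_n^\infty[u]$ is a contraction of the ball $|u|_n\le1/2$, for all $|t|\le n$. Let $u$ be its fixed point, and put $f=F_n^\infty[u]$ and $\phi=u^0+Gf$. These are holomorphic in $|t|<n$. By Lemma~\ref{conv} their Taylor coefficients are the limits of those of the tree expansion. This proves (b), once $\phi$ is shown to be the limit of $\phi_N$.

For $J\ge n$, \eqref{chain} shows that $u_J=u^0+Q_Jf$ solves the limiting effective equation of level $J$, with $|u_J|_J\le1/2$. On $\Omega_n^\infty\cap\Omega_J^N$ the norm $\|F_J^N-F_J^\infty\|_J$ tends to zero in probability, by Lemma~\ref{conv} and the geometric tails in \eqref{bound}. When it is small, \eqref{stab} at level $J$ shows that the bound $3/4$ is never reached. So $\phi_N$ exists up to $4^{-n}$, and $\phi_N-\phi=G(f_N-f)$ is small as a distribution. Since $\mathrm P(\Omega_J^N)\ge1-C2^{-J}$ and $J$ is arbitrary, (a) follows.

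For (c), let $e$ be a constant unit vector with $V(e)\ne0$, and take $\phi_0=s\kappa_n^\alpha e$ with $|s|\le1/8$. For large $n$ we can arrange $|u^0|_n\le1/4$. On $\Omega_n^\infty$ we have $|u-u^0|_n\lesssim\rho_n$, and so $V(u)=V(\phi_0)+O(\rho_n\kappa_n^\beta)$ for $0<\tau<4^{-n}$. Test against $\chi=K_n$, which is supported in this interval and has integral one. By \eqref{FV} and $E_n\rho_n=\kappa_n^\beta$,
\begin{equation}\label{nonlin}
\int\chi\,(\d_\tau-\d^2+m^2)\phi=\kappa_n^\beta\Big(s^{\beta/\alpha}V(e)+O(n^{-1/2})\Big).
\end{equation}
The exponent $\beta/\alpha$ is $3$ or $2$, so for large $n$ this is not an affine function of $s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{global}]
We apply the maximum principle at a scale adapted to the size of the field, an idea taken from \cite{MW,CMW,DGR}. Work on $\Omega_n^N$ and before the time $S$. Measure lengths in units of $2^{-n}$, times in units of $4^{-n}$ and fields in units of $2^n$, and write $\rho=\rho_n$. Then $|u|\le\rho$ and $|\d^\nu u|\le\rho^2$ for $1\le\ord\nu\le6$, while $u^0$ and its derivatives are $O(2^{-n})$.

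The field $v=u-u^0$ vanishes for $\tau\le0$ and satisfies
$$(\d_\tau-\d^2+4^{-n}m^2)v=H,\qquad H=L*f_N .$$
Here $L=(\d_\tau-\d^2+4^{-n}m^2)Q_n$ is smooth, retarded and supported in $|\tau|,|x|\le1$, with $\int L=1+O(4^{-n})$. By \eqref{effeq} and \eqref{FV}, $H$ and each of its derivatives are $O(\rho^3)$. Since $v$ varies by $O(\rho^2)$ over the support of $L$, we also have
$$H=-\frac\lambda{3!}v^3+O(n^{-1/2}\rho^3).$$
At a positive maximum of $v$ the left-hand side of the equation is non-negative, and at a negative minimum it is non-positive. Hence $\sup|v|\lesssim n^{-1/6}\rho$.

Now use Duhamel's formula over a time $\ell^2\ge1$. In the integral term put one spatial derivative on the heat kernel and the others on $H$. Every spatial derivative of $v$ of positive order is then $\lesssim\ell^{-1}\sup|v|+\ell\rho^3$. With $\ell=n^{-1/12}/\rho$ this is $O(n^{-1/12}\rho^2)$. The equation gives the same bound for derivatives involving $\tau$.

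Thus $|u|_n\le|u^0|_n+Cn^{-1/12}<1/2$ for large $n$, uniformly in $N$ and $T$. It follows that $S=T$ on $\Omega_n^N$. On $\Omega_n^N\cap\Omega_n^{N'}$, \eqref{stab} bounds $\|f_N-f_{N'}\|_n$ by $C_{n,T}\|F_n^N-F_n^{N'}\|_n$, which tends to zero in probability. The complement of this event has probability $O((1+T)2^{-n})$, and $n$ is arbitrary. So $\phi_N$ is Cauchy in probability.
\end{proof}

\end{document}
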